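\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}^{\prime}}
\newcommand{\Sp}{\mathbb{S}^{2m+1}}

\begin{document}
\title[Positive solutions of the Frank--Lieb equation]{Classification of Positive Solutions of the Frank--Lieb Equation on the CR Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all positive solutions of the Euler--Lagrange equation of the Frank--Lieb inequality on $\Sp$, for every order and every subcritical or critical exponent. This solves a problem of Hang and Wang. We also treat more general nonlinearities and the logarithmic endpoint. The proof extends a solution to a plurisubharmonic function on the ball and applies a Perron--Frobenius argument to its complex Hessian.
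\end{abstract}
\maketitle

\section{Introduction}

Frank and Lieb \cite{FL} found the sharp form of the Hardy--Littlewood--Sobolev inequality on the Heisenberg group $\mathbb{H}^m$. We recall its equivalent version on the unit sphere $\Sp\subset\mathbb{C}^{m+1}$, $m\geq1$, with surface measure $d\sigma$. Put $Q=2m+2$, and for $0<\lambda<Q$ let
\[
I_\lambda f(\xi)=\int_{\Sp}\frac{f(\eta)}{|1-\xi\cdot\bar\eta|^{\lambda/2}}\,d\sigma(\eta),\qquad
E=I_\lambda1=\frac{2\pi^{m+1}\Gamma((Q-\lambda)/2)}{\Gamma^2((2Q-\lambda)/4)} .
\]

\begin{theorem}[Frank--Lieb]\label{tFL}
Let $p=2Q/(2Q-\lambda)$ and $p'=p/(p-1)$. Then
\begin{equation}\label{HLS}
\|I_\lambda f\|_{p'}\leq E\,|\Sp|^{1-2/p}\|f\|_p ,
\end{equation}
with equality exactly for $f=c\,|1-\xi\cdot\bar x|^{-(2Q-\lambda)/2}$, where $c\in\mathbb C$ and $|x|<1$.
\end{theorem}

Hang and Wang \cite{HW} gave a shorter proof of (\ref{HLS}). They take maximizers $u_p$ for the subcritical exponents $p>2Q/(2Q-\lambda)$ and show that these tend to a constant as $p$ decreases to the critical value. Both proofs use the second variation, so they apply only to maximizers. Hang and Wang asked for the classification of \emph{all} positive solutions of the Euler--Lagrange equation
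\begin{equation}\label{EL}
I_\lambda u=u^{p-1}\quad\text{on }\Sp
\end{equation}
for all $p\geq2Q/(2Q-\lambda)$. Our main result answers this question.

\begin{theorem}\label{tmain}
Let $0<\lambda<Q$ and $2Q/(2Q-\lambda)\leq p<\infty$. Let $u\in L^p(\Sp)$ be a nonnegative, nonzero solution of (\ref{EL}).
\begin{enumerate}
\item If $p>2Q/(2Q-\lambda)$, then $u$ is constant.
\item If $p=2Q/(2Q-\lambda)$, then for some $x\in\mathbb{C}^{m+1}$ with $|x|<1$,
\[
u(\xi)=E^{1/(p-2)}\Big(\frac{1-|x|^2}{|1-\xi\cdot\bar x|^2}\Big)^{(2Q-\lambda)/4}.
\]
\end{enumerate}
\end{theorem}

The proof does not use Theorem \ref{tFL}, which follows from Theorem \ref{tmain} together with its equality cases. The argument is not limited to powers.

\begin{theorem}\label{tgen}
Let $0<\lambda<Q$ and $q_*=(2Q-\lambda)/\lambda$. Let $f\in C^2(0,\infty)$ be positive, with
\begin{equation}\label{hyp}
0<tf''(t)\leq(q_*-1)f'(t),\qquad tf'(t)/f(t)\ \text{nondecreasing}.
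\end{equation}
Let $v$ be a positive continuous solution of $v=I_\lambda(f(v))$. Then either $v$ is constant, or $f$ is a multiple of $t^{q_*}$ on the range of $v$ and $v=c\,|1-\xi\cdot\bar x|^{-\lambda/2}$ with $|x|<1$.
\end{theorem}

Condition (\ref{hyp}) holds for every nonlinear finite sum $\sum c_it^{q_i}$ with $c_i>0$ and $1\leq q_i\leq q_*$. We also settle the endpoint $\lambda=0$.

\begin{theorem}\label{tlog}
Let $0<\kappa\leq m+1$, and let $u>0$ satisfy $\int u\,d\sigma=1$ and
\begin{equation}\label{log}
\log u(\xi)=2\kappa\int_{\Sp}\log\frac1{|1-\xi\cdot\bar\eta|}\,u(\eta)\,d\sigma(\eta)+\mathrm{const}.
\end{equation}
If $\kappa<m+1$, then $u$ is constant. If $\kappa=m+1$, then $u=c\,|1-\xi\cdot\bar x|^{-Q}$ with $|x|<1$.
\end{theorem}

For $\kappa=m+1$, (\ref{log}) is the Euler--Lagrange equation of the sharp logarithmic inequality of Branson, Fontana and Morpurgo \cite{BFM}, who determined its extremals.

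On the round sphere, such classifications are obtained by moving planes or moving spheres \cite{CLO,LiY}. In the CR setting most earlier work concerns $\lambda=Q-2$, where (\ref{EL}) is a second order PDE. For this $\lambda$, part (2) of Theorem \ref{tmain} is due to Jerison and Lee \cite{JL}, and subcritical rigidity is due to Ma, Ou and Wu \cite{MOW}. The finite energy assumption of \cite{JL} on $\mathbb H^m$ has since been removed \cite{CLMR,LiJ}. These works rely on divergence identities of Jerison--Lee type.

For general $\lambda$ and critical $p$, local rigidity of the solutions in (2) is proved in \cite{LRSZ}. The global critical classification is stated by Prajapat and Varghese \cite{PV}, with a moving plane argument on $\mathbb H^m$. We rely on \cite{LRSZ} for their statement and have not checked that argument; the obstacles to reflection methods on $\mathbb H^m$ are discussed in \cite{LiJ}. For part (2) we therefore claim an independent proof by a different method. To our knowledge, part (1) and Theorem \ref{tgen} are new for every $\lambda\neq Q-2$, and Theorem \ref{tlog} is new. The Cayley transform turns the subcritical equation (\ref{EL}) into an equation with a nonconstant weight, so it is not covered by results on translation invariant equations such as \cite{MO,PV}.

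Here is the idea of the proof. We extend $I_\lambda/E$ to a positivity preserving operator $G$ on the closed ball. A homogenized complex Hessian intertwines $G$ with a second operator $K$, whose kernel is positive and symmetric. Monotone iteration extends $v$ to a plurisubharmonic solution of the corresponding equation on the ball. One trace of its Hessian is then a subsolution, and another a supersolution, of the same linear equation. The symmetry of $K$ forces equality, and this determines $v$. The homogenization is suggested by the ambient construction of CR invariant operators \cite{GG}. Our extension is nonlinear and differs from that of \cite{FGMT}.

Section 2 introduces $K$, proves the rigidity statement, and applies it to the logarithmic case, where no iteration is needed. Section 3 constructs $G$. Theorems \ref{tmain} and \ref{tgen} are proved in Section 4. Section 5 contains consequences and questions.

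\section{Proof in the logarithmic case}

From now on $n=m+1$, $B$ is the open unit ball of $\mathbb C^n$, $S=\partial B$, and $d\mu=(1-|z|^2)\,dz$, where $dz$ is Lebesgue measure. We set up the tools for all $0\leq\lambda<Q$. Write
\[
\alpha=\lambda/4,\qquad\beta=n-\alpha,\qquad\gamma=n-2\alpha>0,\qquad E=|S|\,\frac{\Gamma(n)\Gamma(\gamma)}{\Gamma(\beta)^2}.
\]

We use the following facts from \cite[\S\S1.4, 2.2, 3.3]{R}. For $z\in B$ there is an involutive automorphism $\varphi_z$ of $B$ exchanging $0$ and $z$, and for $w,w'\in\bar B$
\begin{equation}\label{mob}
1-\varphi_z(w)\cdot\overline{\varphi_z(w')}=\frac{(1-|z|^2)(1-w\cdot\bar w')}{(1-w\cdot\bar z)(1-z\cdot\bar w')}.
\end{equation}
With $P_z(w)=(1-|z|^2)|1-w\cdot\bar z|^{-2}$, the Jacobian of $\varphi_z$ is $P_z^n$ for $\sigma$ and $P_z^{n+2}$ for $\mu$. Moreover $\int_S|\xi_1|^{2i}d\sigma=|S|\,i!/(n)_i$, where $(b)_i=b(b+1)\cdots(b+i-1)$. Finally,
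\begin{equation}\label{FR}
\sup_{z\in\bar B}\int_S\frac{d\sigma(\eta)}{|1-z\cdot\bar\eta|^{s}}<\infty\ \ (s<n),\qquad
\sup_{z\in B}\int_B\frac{d\mu(w)}{|1-z\cdot\bar w|^{s}}<\infty\ \ (s<n+2).
\end{equation}

Let $X_j=\partial_j=\partial/\partial z_j$ for $1\leq j\leq n$, and let $X_0=\sum z_j\partial_j$. For $b>0$ define a matrix $L^bF$ by
\[
L^b_{jk}F=(\delta_{j0}+b^{-1}X_j)(\delta_{k0}+b^{-1}\bar X_k)F,\qquad0\leq j,k\leq n .
\]
Up to signs and the factor $b^{-2}$, this is the complex Hessian of $|z_0|^{-2b}F(z/z_0)$ at $z_0=1$. For $x,y\in B$ let
\[
\Phi^b_{x,y}(z)=(1-z\cdot\bar x)^{-b}(1-y\cdot\bar z)^{-b}.
\]
With the convention $x_0=y_0=1$, differentiation gives
\begin{equation}\label{LPhi}
L^b_{jk}\Phi^b_{x,y}=\bar x_jy_k\,\Phi^{b+1}_{x,y}.
\end{equation}

Let $\mathcal R$ be the space of $F\in C(\bar B)$ whose distributional derivatives $\partial_jF$, $\bar\partial_jF$, $\partial_j\bar\partial_kF$ belong to $L^\infty(B)$. By mollification, the usual chain rule holds for these derivatives.

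\begin{lemma}\label{dense}
Let $b>0$. The span of the $\Phi^b_{x,y}$ is dense in $C^2(\bar B)$. Every $F\in\mathcal R$ is a uniform limit of functions in this span whose first derivatives and $\partial\bar\partial$-derivatives converge to those of $F$ in $L^1(B)$.
\end{lemma}

\begin{proof}
The derivatives of $\Phi^b_{x,y}$ in $(\bar x,y)$ at $x=y=0$ are nonzero multiples of all the monomials in $z,\bar z$. Polynomials are dense in $C^2(\bar B)$, so the first claim follows. For the second, replace $F$ by $F(rz)$ with $r\nearrow1$, mollify, and apply the first.
\end{proof}

\begin{lemma}\label{mom}
Let $b>0$, and let $\nu$ be a unitarily invariant measure on $\bar B$ with $\int|\zeta|^{2i}d\nu=(\gamma)_i(n)_i/(b)_i^2$ for all integers $i\geq0$. Put
\[
G_\nu F(z)=(1-|z|^2)^\gamma\int_{\bar B}F(\varphi_z(\zeta))\,|1-\zeta\cdot\bar z|^{-2b}\,d\nu(\zeta),\qquad z\in B.
\]
Then $G_\nu\Phi^b_{x,y}=(1-y\cdot\bar x)^{-\gamma}\Phi^{b-\gamma}_{x,y}$. In particular $G_\nu1=1$.
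\end{lemma}

\begin{proof}
Both sides are holomorphic in $(\bar x,y)$, so it is enough to take $y=x$. Let $x'=\varphi_z(x)$. The binomial series gives
\[
\int|1-\zeta\cdot\bar x'|^{-2b}d\nu=\sum_i\frac{(b)_i^2}{i!^2}\,\frac{i!}{(n)_i}\,\frac{(\gamma)_i(n)_i}{(b)_i^2}\,|x'|^{2i}=(1-|x'|^2)^{-\gamma}.
\]
By (\ref{mob}),
\[
(1-\varphi_z(\zeta)\cdot\bar x)(1-\zeta\cdot\bar z)=(1-z\cdot\bar x)(1-\zeta\cdot\bar x'),\qquad 1-|x'|^2=(1-|x|^2)P_z(x).
\]
Hence
\[
G_\nu\Phi^b_{x,x}(z)=\frac{(1-|z|^2)^\gamma}{|1-z\cdot\bar x|^{2b}(1-|x'|^2)^{\gamma}}=(1-|x|^2)^{-\gamma}\Phi^{b-\gamma}_{x,x}(z).\qedhere
\]
\end{proof}

It is essential that $\nu$ can be chosen positive for both $b=\beta$ and $b=\beta+1$. Let
\[
h(t)=\sum_{l\geq0}\frac{(\alpha+1)_l^2}{l!\,(l+1)!}(1-t)^l\geq1,\qquad0<t\leq1,
\]
and define
\[
d\nu_0=E^{-1}\big(d\sigma+2\alpha^2h(|\zeta|^2)\,d\zeta\big),\qquad d\nu_1=2\beta^2E^{-1}h(|\zeta|^2)\,d\mu(\zeta).
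\]
In the coordinates $\zeta=\sqrt t\,\xi$ we have $d\zeta=\frac12t^{n-1}dt\,d\sigma(\xi)$. Integrate term by term, using $\int_0^1t^{i+n-1}(1-t)^ldt=l!/(i+n)_{l+1}$. Gauss's formula ${}_2F_1(a,a;c;1)=\Gamma(c)\Gamma(c-2a)/\Gamma(c-a)^2$, valid for $c>2a\geq0$, then gives
\begin{equation}\label{nu}
\begin{aligned}
\int|\zeta|^{2i}d\nu_0&=\frac{|S|}E\,{}_2F_1(\alpha,\alpha;i+n;1)=\frac{(\gamma)_i(n)_i}{(\beta)_i^2},\\
\int|\zeta|^{2i}d\nu_1&=\frac{\beta^2|S|}E\,\frac{{}_2F_1(\alpha+1,\alpha+1;i+n+2;1)}{(i+n)(i+n+1)}=\frac{(\gamma)_i(n)_i}{(\beta+1)_i^2}.
\end{aligned}
\end{equation}
Let $K=G_{\nu_1}$, with $b=\beta+1$. By Lemma \ref{mom} and (\ref{LPhi}),
\begin{equation}\label{KL}
K\big(L^\beta_{jk}\Phi^\beta_{x,y}\big)=\bar x_jy_k(1-y\cdot\bar x)^{-\gamma}\Phi^{\alpha+1}_{x,y}.
\end{equation}
Substitute $\zeta=\varphi_z(w)$ in the definition of $K$. Then $|1-\zeta\cdot\bar z|=(1-|z|^2)/|1-w\cdot\bar z|$, and the powers of $1-|z|^2$ cancel because $\gamma+n=2\beta$. We obtain
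\begin{equation}\label{ker}
KF(z)=\int_BK(z,w)F(w)\,d\mu(w),\qquad K(z,w)=\frac{2\beta^2}{E}\,\frac{h(|\varphi_z(w)|^2)}{|1-z\cdot\bar w|^{2\alpha+2}}.
\end{equation}
This kernel is symmetric by (\ref{mob}) and is bounded below by a positive constant. As $K1=1$, the operator $K$ is a contraction on $L^\infty$ and on $L^1(\mu)$. It acts on matrices entry by entry.

Next we need some linear algebra. For a Hermitian matrix $M=(M_{jk})_{0\leq j,k\leq n}$ put
\[
\tr M=\sum_{j\geq1}M_{jj},\qquad\ell(M)=M_{00}-\tr M .
\]
Fix $z\in B$, and let $\hat z=(1,-z_1,\dots,-z_n)$ and $e=(1,0,\dots,0)$. If $U=\sum\hat z_jM_{jk}\overline{\hat z_k}$ is positive, there is a unique decomposition
\begin{equation}\label{dec}
M=U(A\otimes\bar A+\Omega),\qquad\sum_j\hat z_jA_j=1,\qquad\sum_j\hat z_j\Omega_{jk}=0 .
\end{equation}
It is given by $UA_j=\sum_kM_{jk}\overline{\hat z_k}$. We write $a=A-e$ and $a'=(a_1,\dots,a_n)$, so that $a_0=z\cdot a'$. We call $M$ \emph{admissible} at $z$ if $U>0$, $M\geq0$ and $\ell(M)\geq0$.

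\begin{lemma}\label{alg}
Let $M$ be admissible at $z$, let $F_0\geq F_1\geq F_2>F_3\geq0$, and put $N=F_2/U$ and
\begin{equation}\label{Mt}
\widetilde M=F_0\,e\otimes e+F_1(a\otimes e+e\otimes\bar a)+F_2\,a\otimes\bar a+F_3\,\Omega .
\end{equation}
Then $\Omega\geq0$ and
\[
\tr\widetilde M=N\tr M-\varepsilon,\qquad\ell(\widetilde M)=N\ell(M)+\rho,
\]
where $\varepsilon=(F_2-F_3)\tr\Omega\geq0$ and
\begin{equation}\label{rho}
\rho\geq(F_0-F_1)+(1-|z|^2)\big((F_1-F_2)|a'|^2+\varepsilon\big)\geq0 .
\end{equation}
If also $F_0F_2\geq F_1^2$, then $\widetilde M\geq0$.
\end{lemma}

\begin{proof}
Testing $M\geq0$ on the vectors $c-(c\cdot A)\hat z$, $c\in\mathbb C^{n+1}$, shows that $\Omega\geq0$. Since $\Omega_{00}=\sum_{j,k\geq1}z_j\bar z_k\Omega_{jk}\leq|z|^2\tr\Omega$, we have
\[
-\ell(\Omega)\geq(1-|z|^2)\tr\Omega\geq0 .
\]
Thus $\ell(M)\geq0$ implies $|1+a_0|^2\geq|a'|^2$, and therefore
\[
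1+2\operatorname{Re}a_0\geq(1-|z|^2)|a'|^2 .
\]
Now apply $\tr$ and $\ell$ to the identity
\[
\widetilde M=NM+(F_0-F_1)e\otimes e+(F_1-F_2)(e\otimes e+a\otimes e+e\otimes\bar a)-(F_2-F_3)\Omega .
\]
The last assertion is immediate from (\ref{Mt}).
\end{proof}

The following rigidity statement drives all three theorems. Its last step is the classical Perron--Frobenius argument.

\begin{proposition}\label{rig}
Let $M$ and $F_0\geq F_1\geq F_2>F_3\geq0$ be bounded and measurable on $B$. Suppose that $M(z)$ is admissible at almost every $z$, that $U$ is bounded below by a positive constant, and that $M=K\widetilde M$. Then there is $x\in B$ such that
\[
A_j(z)=\frac{\bar x_j}{1-z\cdot\bar x}\quad\text{a.e.},\qquad0\leq j\leq n .
\]
If $x\neq0$, then $F_0=F_1$ a.e.
\end{proposition}

\begin{proof}
The quantities $A,\Omega,N,\varepsilon,\rho$ are all bounded. The nonnegative functions $\psi=\tr M$ and $\phi=\ell(M)$ satisfy
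\[
\psi=K(N\psi-\varepsilon),\qquad\phi=K(N\phi+\rho).
\]
Since $K$ is symmetric, $\int\psi(N\phi+\rho)\,d\mu=\int\phi(N\psi-\varepsilon)\,d\mu$. That is,
\[
\int_B(\psi\rho+\phi\varepsilon)\,d\mu=0 .
\]
Hence $\psi\rho=0$ a.e. As $\psi=U(|a'|^2+\tr\Omega)$, (\ref{rho}) gives $\tr\Omega=0$. Then $\Omega_{00}=0$ too, so $\Omega=0$. Thus $\psi=U|a'|^2=K(N\psi)$. If $\psi=0$ a.e., then $A=e$ and we take $x=0$.

Otherwise $\psi$ is bounded below by a positive constant, because the kernel is. Then $\rho=0$ and $a'\neq0$ a.e., so $F_0=F_1=F_2$ by (\ref{rho}). Consequently $\widetilde M=NM$ and $M=K(NM)$. Fix $j,k$ and let $g=M_{jk}/\psi$. Since $K(N\psi)=\psi$ and $K(N\psi g)=\psi g$,
\begin{multline*}
\iint K(z,w)\,(N\psi)(z)\,(N\psi)(w)\,|g(z)-g(w)|^2\,d\mu(z)\,d\mu(w)\\
=2\int N\psi^2|g|^2d\mu-2\int N\psi^2|g|^2d\mu=0 .
\end{multline*}
So the matrix $M/\psi=|a'|^{-2}A\otimes\bar A$ is constant, and $A(z)$ is a multiple of a fixed vector. Because $\ell(M)\geq0$, this vector can be taken to be $(1,\bar x_1,\dots,\bar x_n)$ with $|x|\leq1$. The normalization in (\ref{dec}) gives the stated formula. Finally $|x|<1$ because $A_0$ is bounded.
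\end{proof}

\begin{proof}[Proof of Theorem \ref{tlog}]
Here $\alpha=0$ and $\beta=\gamma=n$. We first show that $u$ is bounded, following Brezis and Merle \cite{BM}. Write $u=u_1+u_2$ with $u_1,u_2\geq0$, $u_1$ bounded and $0<\delta=\|u_2\|_1<n/(4\kappa)$. By (\ref{log}) and Jensen's inequality,
\[
u(\xi)^2\leq C\int_S|1-\xi\cdot\bar\eta|^{-4\kappa\delta}u_2(\eta)\,d\sigma(\eta).
\]
So $u\in L^2$ by (\ref{FR}). The Cauchy--Schwarz inequality in (\ref{log}) then gives $u\in L^\infty$.

Replace $\xi$ by $z\in\bar B$ on the right side of (\ref{log}). This extends $|S|u$ to a positive function $F\in C(\bar B)$ with $\log F$ pluriharmonic. With $\eta_0=1$, put
\[
A_j(z)=\int_S\frac{\bar\eta_j}{1-z\cdot\bar\eta}\,u(\eta)\,d\sigma(\eta),\qquad a=A-e,\qquad\tau=\kappa/n\in(0,1].
\]
Then $\sum\hat z_jA_j=1$ and $X_j\log F=\kappa a_j$. Since $n\geq2$, (\ref{FR}) shows that $A$ is bounded. Hence $F\in\mathcal R$ and
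\[
L^nF=F\,(e+\tau a)\otimes\overline{(e+\tau a)}\geq0 .
\]
The function $c\mapsto|1+z\cdot c|^2-|c|^2$ is concave on $\mathbb C^n$. It is nonnegative at $0$ and at each point $\bar\eta/(1-z\cdot\bar\eta)$, $\eta\in S$. As $\tau a'$ is an average of these points, $\ell(L^nF)\geq0$. Therefore $M=K(L^nF)$ is bounded, $M\geq0$ and $\ell(M)\geq0$.

We claim that for every $H\in\mathcal R$ and almost every $z$,
\[
\sum_kK(L^n_{jk}H)(z)\,\overline{\hat z_k}=\frac1{|S|}\int_S\frac{\bar\eta_j}{1-z\cdot\bar\eta}\,H(\eta)\,d\sigma(\eta).
\]
For $H=\Phi^n_{x,y}$ both sides equal $\bar x_j(1-y\cdot\bar x)^{-n}(1-z\cdot\bar x)^{-1}$. On the left this is (\ref{KL}). On the right it is the Cauchy formula $g(x)=|S|^{-1}\int_Sg(\eta)(1-\eta\cdot\bar x)^{-n}d\sigma$ for antiholomorphic $g\in C(\bar B)$ \cite[\S3.2]{R}. Lemma \ref{dense} gives the claim.

Taking $H=F$, we see that the decomposition (\ref{dec}) of $M$ has $U=1$ and the vector $A$ defined above. So $M$ is admissible, and $L^nF=\widetilde M$ with
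\[
(F_0,F_1,F_2,F_3)=(F,\tau F,\tau^2F,0).
\]
Proposition \ref{rig} yields $\partial_j\log F=\kappa\bar x_j/(1-z\cdot\bar x)$, with $x=0$ unless $\tau=1$. Hence $F=c\,|1-z\cdot\bar x|^{-2\kappa}$.
\end{proof}

\section{Preliminaries for the general case}

From here on $0<\lambda<Q$. Let $G=G_{\nu_0}$, with $b=\beta$. This operator preserves positivity, and Lemma \ref{mom} applies to it by (\ref{nu}). For $g\in C(S)$ put
\[
\mathcal Pg(z)=E^{-1}\int_S|1-z\cdot\bar\eta|^{-2\alpha}g(\eta)\,d\sigma(\eta),\qquad z\in\bar B .
\]
By (\ref{FR}) these kernels are bounded in $L^s(S)$ for some $s>1$. Hence $\mathcal Pg\in C(\bar B)$, and the same holds for $g\in L^r(S)$ when $r$ is large. On $S$ we have $\mathcal Pg=E^{-1}I_\lambda g$.

\begin{proposition}\label{G}
The operator $G$ is a contraction on $C(\bar B)$ with the following properties.
\begin{enumerate}
\item $GF=E^{-1}I_\lambda(F|_S)$ on $S$.
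\item $GF\geq\mathcal P(F|_S)$ if $F\geq0$.
\item $L^\alpha(GF)=K(L^\beta F)$ as distributions in $B$ if $F\in\mathcal R$.
\end{enumerate}
Moreover, $G$ maps real functions in $\mathcal R$ into $\mathcal R$.
\end{proposition}

\begin{proof}
We have $G1=1$, so $\sup_B|GF|\leq\sup_{\bar B}|F|$. Also
\begin{equation}\label{GPhi}
G\Phi^\beta_{x,y}=(1-y\cdot\bar x)^{-\gamma}\Phi^\alpha_{x,y}.
\end{equation}
By Lemma \ref{dense}, $GF$ extends continuously to $\bar B$ for every $F\in C(\bar B)$.

For $\xi\in S$, a change of variables and (\ref{mob}) give
\[
E=\int_S|1-\varphi_x(\xi)\cdot\overline{\varphi_x(\eta)}|^{-2\alpha}P_x(\eta)^n\,d\sigma(\eta)=P_x(\xi)^{-\alpha}I_\lambda(P_x^\beta)(\xi).
\]
By (\ref{GPhi}) this is (1) for $F=\Phi^\beta_{x,x}$. Holomorphy in $(\bar x,y)$ and density give (1) in general.

For (2), keep only the part $E^{-1}d\sigma$ of $\nu_0$ and substitute $\zeta=\varphi_z(\eta)$. As in (\ref{ker}), the powers of $1-|z|^2$ cancel, and what remains is $\mathcal P(F|_S)(z)$.

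For $F=\Phi^\beta_{x,y}$, (3) follows from (\ref{GPhi}), (\ref{LPhi}) and (\ref{KL}). It extends to $\mathcal R$ by Lemma \ref{dense}, since $K$ is bounded on $L^1(\mu)$. In particular $L^\alpha(GF)$ is bounded. This bounds the first derivatives of $GF$ as well, because $\partial_j=\alpha\sum_k\overline{\hat z_k}\,L^\alpha_{jk}$ for $j\geq1$.
\end{proof}

\begin{lemma}\label{smooth}
There is an integer $d$ such that $K^d$ is bounded from $L^1(\mu)$ to $L^\infty$.
\end{lemma}

\begin{proof}
The coefficients of $h$ are $O(l^{2\alpha-1})$. Comparison with the binomial series gives $h(t)\leq Ct^{-2\alpha}$. Choose $d$ so large that $s=d/(d-1)$ satisfies $2\alpha s<n$ and $(2\alpha+2)s<n+2$. We claim that
\[
\sup_{z\in B}\int_BK(z,w)^s\,d\mu(w)<\infty .
\]
The region $|\varphi_z(w)|\geq1/2$ is handled by (\ref{FR}). In the remaining region we substitute $w=\varphi_z(\zeta)$ and obtain the bound
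\[
C(1-|z|^2)^{n+2-(2\alpha+2)s}\int_{|\zeta|<1/2}|\zeta|^{-4\alpha s}\,d\zeta\leq C .
\]
By the claim and symmetry, $K$ maps $L^1(\mu)$ to $L^s(\mu)$ and $L^d(\mu)$ to $L^\infty$. By interpolation it maps $L^{d/i}(\mu)$ to $L^{d/(i-1)}(\mu)$ for $1\leq i\leq d$.
\end{proof}

The last lemma is the standard Brezis--Kato argument \cite{BK}. It uses the Folland--Stein theorem \cite{FS}: $I_\lambda$ is bounded from $L^t(S)$ to $L^r(S)$ when $1<t<r<\infty$ and $1/t=1/r+\gamma/n$.

\begin{lemma}\label{reg}
Under the hypotheses of Theorem \ref{tmain}, $u$ is continuous and positive.
\end{lemma}

\begin{proof}
Let $v=u^{p-1}$ and $q=1/(p-1)\leq q_*=\beta/\alpha$. Then $v=I_\lambda(v^q)$ and $v\in L^{q+1}\cap L^{2Q/\lambda}$. For $R>1$ put $V_R=v^{q-1}1_{\{v>R\}}$. Then $\|V_R\|_{n/\gamma}\to0$ as $R\to\infty$. This is clear if $q\leq1$. If $q>1$ it follows from $(q+1)/(q-1)\geq n/\gamma$.

Fix a finite $r>2Q/\lambda$. For large $R$, the operator $g\mapsto I_\lambda(V_Rg)$ has norm less than $1$ on both $L^{2Q/\lambda}$ and $L^r$. The function $v-I_\lambda(V_Rv)$ is bounded, so the Neumann series gives $v\in L^r$. As $r$ is arbitrary, $v=I_\lambda(v^q)$ is continuous. It is positive because the kernel is.
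\end{proof}

\section{Proof of the classification}

Let $f$ and $v$ be as in Theorem \ref{tgen}. After multiplying $f$ by $E$, we may assume that $v=E^{-1}I_\lambda(f(v))$. Write $\dot f=tf'$, $\ddot f=t(tf')'$ and $\theta=\alpha/\beta=1/q_*$. Condition (\ref{hyp}) says that
\begin{equation}\label{hyp2}
0<\dot f<\ddot f\leq q_*\dot f,\qquad\dot f^2\leq f\ddot f .
\end{equation}
These inequalities also imply $\dot f\leq q_*f$.

For positive $U\in C(\bar B)$ set $TU=G(f(U))$. The map $T$ preserves positivity and order, and it is continuous in the uniform norm. Let
\[
\mathcal C=\{U\in\mathcal R:\ U>0\text{ on }\bar B,\ \ L^\alpha U\geq0\text{ and }\ell(L^\alpha U)\geq0\text{ a.e.}\}.
\]
We write $\psi(U)=\tr L^\alpha U=\Delta U/(4\alpha^2)$, where $\Delta$ is the Euclidean Laplacian.

\begin{lemma}\label{inv}
Let $U\in\mathcal C$. Then $M=L^\alpha U$ is admissible a.e. Its decomposition (\ref{dec}) is given by $U$ itself and
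\[
a_j=\alpha^{-1}X_j\log U,\qquad\Omega_{jk}=\alpha^{-2}X_j\bar X_k\log U .
\]
We have $L^\alpha(TU)=K\widetilde M$, where $\widetilde M$ is formed with
\begin{equation}\label{Fi}
(F_0,F_1,F_2,F_3)=\big(f(U),\ \theta\dot f(U),\ \theta^2\ddot f(U),\ \theta^2\dot f(U)\big).
\end{equation}
Moreover $TU\in\mathcal C$, and $\psi(TU)\leq K(N\psi(U))$ with $N=\theta^2\ddot f(U)/U$.
\end{lemma}

\begin{proof}
With $a$ and $\Omega$ as stated, the chain rule gives
\[
X_jf(U)=\alpha\dot f(U)\,a_j,\qquad X_j\bar X_kf(U)=\alpha^2\big(\ddot f(U)\,a_j\bar a_k+\dot f(U)\,\Omega_{jk}\big).
\]
The same formulas for the identity function give $L^\alpha U=U(A\otimes\bar A+\Omega)$ with $A=e+a$. The side conditions in (\ref{dec}) hold because $\sum\hat z_jX_j=0$. For the given $f$, the formulas say that $L^\beta f(U)=\widetilde M$. Proposition \ref{G} now gives $TU\in\mathcal R$ and $L^\alpha(TU)=K\widetilde M$.

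By (\ref{hyp2}), $F_0\geq F_1\geq F_2>F_3>0$ and $F_0F_2\geq F_1^2$. Lemma \ref{alg} yields $\widetilde M\geq0$, $\ell(\widetilde M)\geq0$ and $\tr\widetilde M\leq N\psi(U)$. The remaining claims follow because $K$ has a positive kernel.
\end{proof}

\begin{proposition}\label{ext}
There is $U\in\mathcal C$ with $TU=U$ and $U|_S=v$.
\end{proposition}

\begin{proof}
Let $U_0=\mathcal P(f(v))$ and $U_i=T^iU_0$. By parts (1) and (2) of Proposition \ref{G}, $U_i|_S=v$ for all $i$, and $U_1\geq U_0>0$. So the sequence is nondecreasing.

For $0<r<1$ let
\[
U_{0,r}(z)=U_0(rz)=E^{-1}\int_S\Phi^\alpha_{r\eta,r\eta}(z)f(v(\eta))\,d\sigma(\eta).
\]
This function belongs to $\mathcal C$ by (\ref{LPhi}). Hence $U_{i,r}=T^iU_{0,r}\in\mathcal C$. For fixed $i$, $U_{i,r}\to U_i$ uniformly as $r\to1$. Elements of $\mathcal C$ are subharmonic, so $U_i$ is subharmonic too. The maximum principle gives
\[
\min U_0\leq U_i\leq\max v .
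\]

We now bound the derivatives. Fix $i\geq d$. For $r$ close to $1$, the functions $U_{0,r},\dots,U_{i,r}$ take values in $[\frac12\min U_0,\,2\max v]$. Lemmas \ref{inv} and \ref{smooth} then give
\[
\|\psi(U_{i,r})\|_\infty\leq C\|K^d\psi(U_{i-d,r})\|_\infty\leq C\int_B\psi(U_{i-d,r})\,d\mu\leq C,
\]
with constants independent of $i$ and $r$. The last step uses Green's formula
\[
\int_B\Delta V\,d\mu=2\int_SV\,d\sigma-4n\int_BV\,dz,
\]
which holds for $V\in\mathcal R$ by Lemma \ref{dense}. Every $V\in\mathcal C$ satisfies
\[
|\partial_j\bar\partial_kV|\leq\alpha^2\psi(V),\qquad|\partial_jV|^2\leq\alpha^2V\psi(V),
\]
because $L^\alpha V\geq0$ and $\Omega\geq0$. Letting $r\to1$, we find that $\partial_jU_i$ and $\partial_j\bar\partial_kU_i$ are bounded uniformly in $i\geq d$.

Thus the monotone sequence $U_i$ converges uniformly to some $U\in\mathcal R$ with $TU=U$ and $U|_S=v$. The conditions $L^\alpha V\geq0$ and $\ell(L^\alpha V)\geq0$ are linear inequalities for distributions, so they survive both limits. Hence $U\in\mathcal C$.
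\end{proof}

\begin{proof}[Proof of Theorem \ref{tgen}]
Take $U$ from Proposition \ref{ext}. By Lemma \ref{inv}, $M=L^\alpha U$ and the functions (\ref{Fi}) satisfy the hypotheses of Proposition \ref{rig}. So for some $x\in B$,
\[
\partial_j\log U=\frac{\alpha\bar x_j}{1-z\cdot\bar x},\qquad1\leq j\leq n .
\]
Since $U$ is real, $U=c\,|1-z\cdot\bar x|^{-2\alpha}$. If $x=0$, then $v$ is constant. If $x\neq0$, then $F_0=F_1$. This means that $tf'(t)=q_*f(t)$ on the range of $U$, an interval containing the range of $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain}]
By Lemma \ref{reg}, $v=u^{p-1}$ is a positive continuous solution of $v=I_\lambda(v^q)$, where $q=1/(p-1)\leq q_*$.

If $q>1$, Theorem \ref{tgen} applies with $f(t)=t^q$. For $q<q_*$ it shows that $u$ is constant. For $q=q_*$ it shows that $u=cP_x^\beta$. The identity $I_\lambda(P_x^\beta)=EP_x^\alpha$ from the proof of Proposition \ref{G} then gives $c^{p-2}=E$.

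If $q<1$, we evaluate the equation at a maximum and at a minimum of $v$. This gives $(\max v)^{1-q}\leq E\leq(\min v)^{1-q}$, so $v$ is constant. If $q=1$, integration over $S$ gives $E=1$. Then $\max v$ is an average of $v$ with a positive weight, and again $v$ is constant.
\end{proof}

\section{Further remarks}

Theorem \ref{tFL} follows quickly. For $p$ slightly larger than $2Q/(2Q-\lambda)$, Hang and Wang \cite[Section 4]{HW} observe that $\|I_\lambda f\|_{p'}/\|f\|_p$ has a nonnegative maximizer, by compactness. They also show that a multiple of it solves (\ref{EL}), because $I_\lambda$ is positive definite. By Theorem \ref{tmain} this maximizer is constant. So (\ref{HLS}) holds for these $p$, and in the limit for the critical one. If $f\neq0$ gives equality at the critical exponent, then $f$ has constant phase and a multiple of $|f|$ solves (\ref{EL}). Part (2) of Theorem \ref{tmain} identifies it.

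The results can also be read as Liouville theorems for differential and pseudodifferential equations. For $0<s<Q$, the CR intertwining operator $\mathcal A_s$ of order $s$ is a positive multiple of $I_{Q-s}^{-1}$ (see \cite{BFM}). When $s$ is an even integer, it is a CR invariant power of the sub-Laplacian. By Theorem \ref{tgen}, every smooth positive solution of
\[
\mathcal A_sv=cv+v^q\quad\text{on }\Sp,\qquad c\geq0,\quad1<q\leq\frac{Q+s}{Q-s},
\]
is constant, unless $c=0$ and $q=(Q+s)/(Q-s)$.

We close with two questions that our method does not answer. For $s=2$ and subcritical $q$, rigidity persists for a range of negative $c$ \cite{MOW}. Is the same true for other orders? And do the quaternionic and octonionic spheres carry an analogue of the pair $(G,K)$ with positive kernels?

\end{document}
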